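# Optimal rates for Gaussian mixtures with unknown covariances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax rate for estimating a mixture of $k$ Gaussians in $\mathbb R^d$ whose weights, means and component covariances are all unknown. For bounded parameters, with no separation and no lower bound on the weights, the Wasserstein risk is of order
$$(d/n)^{1/(4k)}+n^{-1/(8k-4)},$$
uniformly in $n\ge d$. We also find the local minimax rate for over-fitted mixtures. Finally, we prove that any two $k$-component Gaussian mixtures at total variation distance $\varepsilon$ have mixing measures within $C_k\varepsilon^{1/(4k-2)}$ of each other. This bound is dimension-free, needs no parameter constraints, and has the best possible exponent.

## 1. Introduction

Fix $k\ge2$, $R>0$ and $0<v_-<v_+$. Write $|\cdot|$ for the Euclidean norm of a vector and $\|\cdot\|$ for the operator norm of a matrix. Put
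$$\Theta_d=\{\theta=(\mu,\Sigma):|\mu|\le R,\ v_-I\preceq\Sigma\preceq v_+I\},\qquad \mathsf d(\theta,\theta')=|\mu-\mu'|+\|\Sigma-\Sigma'\|.$$
Let $\mathcal G_{k,d}$ be the set of probability measures on $\Theta_d$ with at most $k$ atoms, and let $P_\Gamma=\int N(\mu,\Sigma)\,d\Gamma$. Let $W$ be the $1$-Wasserstein distance with cost $\mathsf d$.

We observe $n$ independent samples from a law within total variation distance $\eta$ of $P_\Gamma$. The minimax risk is
$$\mathcal R(n,d,\eta)=\inf_{\hat\Gamma}\ \sup_{\Gamma\in\mathcal G_{k,d}}\ \sup_{\mathrm{TV}(Q,P_\Gamma)\le\eta}\mathbb E_{Q^{\otimes n}}W(\hat\Gamma,\Gamma).$$
The classical problem is the case $\eta=0$.

### Previous results

Sharp rates are known when all components share one covariance.

| Model | Rate ($n\ge d$) | Source |
|---|---|---|
| $d=1$, known variance | $n^{-1/(4k-2)}$ | Heinrich–Kahn [HK], Wu–Yang [WY] |
| $d=1$, unknown common variance | $n^{-1/(4k)}$ | [WY] |
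| Known covariance | $(d/n)^{1/4}+n^{-1/(4k-2)}$ | Doss–Wu–Yang–Zhou [DWYZ] |
| Unknown common covariance | $(d/n)^{1/(4k)}$ | Bui [Bu] |

For unequal covariances, the best results are the following.

- Kalai, Moitra and Valiant [KMV, MV] and Belkin and Sinha [BS] proved polynomial learnability, without sharp exponents. By [MV], $4k-2$ moments identify a univariate mixture.
- Hardt and Price [HP] found the univariate sample complexity $\varepsilon^{-12}$ for $k=2$, with weights bounded below. For general $k$ they gave the lower bound $\varepsilon^{-(6k-2)}$.
- Ho and Nguyen [HN] expressed pointwise rates of the over-fitted maximum likelihood estimator through a polynomial system. Zhang and Zhang [ZZ] recently determined the order of that system.
- Liu and Moitra [LM] and Bakshi et al. [B+, Theorem 9.1] proved dimension-free robust identifiability, with an error $\mathrm{poly}_k(\varepsilon)$ of unspecified exponent.

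The uniform minimax rate was unknown even for $d=1$. It is recorded as open by Nguyen and Wei [NW, §3.4] and in the discussion of [ZZ]. Component-specific covariances are also left open in [Bu].

### New results

**Theorem 1.** For all $n,d\ge1$ and $\eta\in[0,1]$,
$$\mathcal R(n,d,\eta)\asymp\min\Big\{1,\ (d/n)^{\frac1{4k}}+n^{-\frac1{8k-4}}+\eta^{\frac1{4k-2}}\Big\},$$
with constants depending only on $k,R,v_\pm$.

Thus, without contamination, a small error $\varepsilon$ requires $\Theta(d\varepsilon^{-4k}+\varepsilon^{-(8k-4)})$ samples. The lower bound $(d/n)^{1/(4k)}$ is due to [Bu]. For general $k$, the upper bound and the other two lower bounds are new.

**Theorem 2.** Fix $d$ and a measure $\Gamma_0$ with exactly $k_0<k$ atoms, all in the interior of $\Theta_d$. For every sufficiently small fixed $r>0$, the minimax $W$-risk (with $\eta=0$) over $\{\Gamma\in\mathcal G_{k,d}:W(\Gamma,\Gamma_0)\le r\}$ is of order
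$$n^{-1/(8(k-k_0)+4)}.$$

For the last theorem we drop all constraints on the parameters. Let $W_{\rm TV}$ be the $1$-Wasserstein distance whose cost is the total variation distance between Gaussian components.

**Theorem 3.** Let $\Gamma,\Gamma'$ be probability measures, each supported on at most $k$ nondegenerate Gaussians on $\mathbb R^d$. Then
$$W_{\rm TV}(\Gamma,\Gamma')\le C_k\,\mathrm{TV}(P_\Gamma,P_{\Gamma'})^{1/(4k-2)},$$
where $C_k$ depends only on $k$. The exponent is optimal in every dimension. For fixed $d$, the minimax $W_{\rm TV}$-risk over this unconstrained class is of order $n^{-1/(8k-4)}+\eta^{1/(4k-2)}$.

Our constants come from compactness and are not explicit. We make no claim of computational efficiency.

### Method

Like Améndola, Faugère and Sturmfels [AFS], we study mixtures through their moment generating functions. In their language, moment vectors of mixtures lie on secant varieties of the Gaussian moment variety, and in cumulant coordinates the moment variety is a linear space. Its points are the truncated series $e^q$, with $q$ an arbitrary quadratic vanishing at $0$. That paper studies generic identifiability. Minimax rates depend instead on how secant planes degenerate.

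We translate and dilate colliding points, and so describe all limits of real secant planes (§2). Evaluation in complex directions gives a dimension reduction (§4). Smoothing a degenerate secant plane produces the hardest pairs of mixtures (§6).

We also use ideas from elsewhere: the sign-change count of [KMV, MV], the rescaling of clusters from [HK], and slicing and two-stage estimation from [DWYZ].

## 2. Sums of exponentials of quadratics

An *exponent* is a real polynomial $q(t)=\alpha t+\beta t^2/2$. Put $\|q\|=|\alpha|+|\beta|^{1/2}$. This is subadditive, and $\|q(\lambda\,\cdot)\|=\lambda\|q\|$ for $\lambda>0$.

An *$N$-term sum* is a function $F=\sum_{j=1}^Nc_je^{q_j}$ with real $c_j$. Zero coefficients and repeated exponents are allowed. Let $[F]_r$ be the coefficient of $t^r$ in its Taylor series, and set
$$F_J=\sum_{j\in J}c_je^{q_j},\qquad |F|_m=\max_{0\le r\le m}|[F]_r|,\qquad \|F\|_{\mathbb D}=\sup_{t\in\mathbb C,\,|t|\le1}|F(t)|.$$
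An index set $J$ is *$\rho$-separated* if $\|q_i-q_j\|\ge\rho$ whenever $i\in J$ and $j\notin J$.

**Lemma 4.** Let $q_1,\dots,q_s$ be distinct exponents, and let $P_i$ be nonzero real polynomials of degree at most $m_i$. Then $G=\sum_iP_ie^{q_i}$ has $[G]_r\neq0$ for some $r\le S:=\sum_i(m_i+2)-2$.

*Proof.* Multiplication by $e^{vt^2/2}$ preserves the order of vanishing, so we may assume all $\beta_i>0$. Let $\varphi_v$ be the density of $N(0,v)$. Then
$$G(t)=\int e^{tx}f(x)\,dx,\qquad f=\sum_iP_i(-\partial)\varphi_{\beta_i}(\cdot-\alpha_i).$$
As $t\to+\infty$, the term of $G$ with lexicographically largest $(\beta_i,\alpha_i)$ dominates. Hence $f\not\equiv0$.

Say that a function or signed measure has at most $S$ sign changes if $\mathbb R$ splits into at most $S+1$ intervals on each of which it is nonnegative or nonpositive. For continuous functions, this means that there is no strict sign alternation at $S+2$ points, a property preserved by pointwise limits. Convolution with a Gaussian does not increase the number of sign changes [Ka].

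We claim that $f$ has at most $S$ sign changes. By perturbation we may assume $\beta_1>\dots>\beta_s$. We use induction on $s$; the case $s=1$ is clear. For $s>1$, the function
$$g=\sum_{i<s}P_i(-\partial)\varphi_{\beta_i-\beta_s}(\cdot-\alpha_i)$$
has at most $S-m_s-2$ sign changes, and $f=\varphi_{\beta_s}*(g+P_s(-\partial)\delta_{\alpha_s})$.

Replace the derivatives of $\delta_{\alpha_s}$ by finite differences supported on the $m_s+1$ points $\alpha_s+jh$, $0\le j\le m_s$. Also set $g$ to zero on $[\alpha_s,\alpha_s+m_sh]$. This cuts at most one interval in two and inserts $m_s+1$ new ones, so the resulting measure has at most $S$ sign changes. Its convolution with $\varphi_{\beta_s}$ tends pointwise to $f$ as $h\downarrow0$. This proves the claim.

There is therefore a nonzero polynomial $P$ of degree at most $S$ with $Pf\ge0$. Then $\int Pf>0$, so $f$ has a nonzero moment of order at most $S$. ∎

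The next lemma describes the limits of secant planes.

**Lemma 5.** Let $F_n=\sum_{j=1}^Nc_{j,n}e^{q_{j,n}}$, where each sequence $q_{j,n}$ converges. Group the indices into blocks $I_1,\dots,I_s$ according to the distinct limits $p_1,\dots,p_s$. Suppose that for each $n$ some $(F_n)_{I_i}$ is not identically zero. Then, along a subsequence, there are $\lambda_n>0$ such that
$$(F_n)_{I_i}/\lambda_n\to P_ie^{p_i}\quad\text{locally uniformly on }\mathbb C.$$
Here the $P_i$ are real polynomials, not all zero, with $\deg P_i\le2|I_i|-2$. The limit $G$ of $F_n/\lambda_n$ satisfies $|G|_{2N-2}>0$.

*Proof.* The last assertion follows from the others by Lemma 4. We use induction on $N$ and pass to subsequences freely. The case $N=1$ is trivial.

Suppose $s\ge2$. Apply the induction hypothesis to each block whose sum is not identically zero, and let $\lambda_n$ be the largest of the resulting normalizing factors. Along a subsequence the ratios of those factors to $\lambda_n$ converge, which gives the conclusion.

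Suppose $s=1$, and put $m=2N-2$ and $\rho_n=\max_j\|q_{j,n}-q_{1,n}\|\to0$. If $\rho_n=0$ infinitely often, the claim is trivial. Otherwise define
$$H_n=e^{-q_{1,n}}F_n,\qquad \tilde H_n(t)=H_n(t/\rho_n).$$
The exponents of $\tilde H_n$ have norm at most $1$. One is zero and one has norm $1$. So the case $s\ge2$ applies to $\tilde H_n$, and $\tilde H_n/\tilde\lambda_n\to\tilde G$ with $|\tilde G|_m>0$.

Since $[H_n]_r=\rho_n^r[\tilde H_n]_r$, this convergence and Cauchy's estimate give
$$\lambda_n:=|H_n|_m\ge c\tilde\lambda_n\rho_n^m,\qquad |[H_n]_r|\le C\tilde\lambda_n\rho_n^r\quad\text{for all }r.$$
Thus $|[H_n]_r|/\lambda_n\le C\rho_n^{r-m}$ for $r>m$. A subsequence of $H_n/\lambda_n$ therefore converges locally uniformly to a nonzero polynomial of degree at most $m$. ∎

**Proposition 6.** Let $F$ be an $N$-term sum and put $m=2N-2$. Let $J$ be $\rho$-separated, with $0<\rho\le1$. In (a)–(c), assume $\|q_j\|\le L$ for all $j$.

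(a) The quantities $|F|_m$, $\|F\|_{\mathbb D}$, $\sup_{t\in[-1,1]}|F(it)|$ and $\int_0^1|F|$ agree up to factors depending only on $N,L$.

(b) $\|F_J\|_{\mathbb D}\le C(N,L,\rho)\|F\|_{\mathbb D}$.

(c) $|F_J(0)|\le C(N,L)\rho^{-m}\|F\|_{\mathbb D}$.

(d) If $\|q_j\|\le L$ is assumed only for $j\in J$, then $|F_J(0)|\le C(N,L)\rho^{-m}\int_0^1|F|$.

*Proof.* (a) and (b). Apply Lemma 5 to a sequence of counterexamples with convergent exponents. All four quantities in (a) converge, after division by $\lambda_n$, to their values at $G$, which are positive. In (b), $J$ is a union of blocks, so $(F_n)_J/\lambda_n$ stays bounded while $F_n/\lambda_n\to G\not\equiv0$. In both cases we get a contradiction.

(c) Use induction on $N$. We may assume that $J$ and its complement are nonempty. Multiplying by $e^{-q_1}$ changes $\|F\|_{\mathbb D}$ by a bounded factor, so assume $q_1=0$. Put $D=2\max_j\|q_j\|$, so that $\rho\le D\le4L$. Let $\tilde F(t)=F(t/D)$.

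The norms of the exponents of $\tilde F$ lie in $[0,1/2]$ and include both endpoints. So the indices split into two nonempty sets $I,I^c$ that are $1/(2N)$-separated for $\tilde F$. Apply the induction hypothesis to $\tilde F_I$ and $\tilde F_{I^c}$, with the $(\rho/D)$-separated sets $J\cap I$ and $J\cap I^c$. Then use (b) and (a):
$$|F_J(0)|\le C(D/\rho)^m\big(\|\tilde F_I\|_{\mathbb D}+\|\tilde F_{I^c}\|_{\mathbb D}\big)\le C(D/\rho)^m|\tilde F|_m.$$
Finally, $|\tilde F|_m\le\max(1,D^{-m})\|F\|_{\mathbb D}$ and $D\le4L$.

(d) Suppose that $|(F_n)_J(0)|>n\rho_n^{-m}\int_0^1|F_n|$ for all $n$, with $J$ fixed. Pass to a subsequence along which $q_{j,n}$ converges for $j\in J$, and every difference $q_{i,n}-q_{j,n}$ either converges or tends to infinity in norm. Convergence of the difference defines equivalence classes $K$ of indices. One class $K_0$ contains $J$. By (c) and (a), applied to $(F_n)_{K_0}$, this sum is nonzero and
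$$\int_0^1|F_n|\Big/\int_0^1|(F_n)_{K_0}|\to0.\tag{1}$$

Along a further subsequence, discard the classes whose sums vanish identically. In each remaining class, factor out one exponential and apply Lemma 5. This gives
$$(F_n)_K=e^{h_{n,K}}G_{n,K},\qquad G_{n,K}\to G_K\not\equiv0,$$
where $h_{n,K}$ is a constant plus an exponent from $K$. For $K_0$ no exponential needs to be factored out. After multiplying $F_n$ by a constant, we may thus take $h_{n,K_0}=0$.

For $K\ne K'$, the coefficient vector of $h_{n,K}-h_{n,K'}$ tends to infinity in norm. Divided by that norm, it converges along a subsequence to a nonzero polynomial. Hence $h_{n,K}(t)-h_{n,K'}(t)$ tends to $+\infty$ or $-\infty$ for all but at most two $t$.

So for all but finitely many $t\in[0,1]$ one class dominates all the others, and $|F_n(t)|$ tends either to $|G_{K_0}(t)|$ or to infinity. Fatou's lemma now contradicts (1). ∎

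## 3. A comparison inequality in every dimension

In §§3–6, constants depend only on $k,R,v_\pm$, except in the proof of Theorem 2.

**Lemma 7.** Let $f_1,\dots,f_M$ be linear or quadratic forms on a Euclidean space. There is a unit vector $u$ with $|f_i(u)|\ge c_M\max_{|x|=1}|f_i(x)|$ for all $i$, where $c_M>0$ depends only on $M$.

*Proof.* Discard zero forms and normalize each maximum to $1$. Restrict to the span of one maximizer of each form, which has dimension at most $M$. The function $(f_i)\mapsto\max_{|u|=1}\prod_i|f_i(u)|$ is continuous and positive on the compact set of normalized tuples. So it is at least some $c_M>0$. Each factor is at most $1$. ∎

**Lemma 8.** Let $\Gamma,\Gamma'$ be probability measures on $N$ points with a pseudometric $\mathsf e$, and let $p\ge1$. Suppose that $\nu=\Gamma-\Gamma'$ satisfies $|\nu(J)|\,\mathsf e(J,J^c)^p\le\varepsilon$ for every nonempty proper subset $J$. Then the Wasserstein distance with cost $\mathsf e$ is at most $N\varepsilon^{1/p}$.

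*Proof.* Take a minimum spanning tree. Deleting an edge $e=\{x_e,y_e\}$ leaves a component $J_e\ni x_e$, and minimality gives $\mathsf e(J_e,J_e^c)=\mathsf e(x_e,y_e)$. For a $1$-Lipschitz function $g$, since $|\nu(J_e)|\le1$,
$$\int g\,d\nu=\sum_e\big(g(x_e)-g(y_e)\big)\nu(J_e)\le\sum_e\mathsf e(J_e,J_e^c)|\nu(J_e)|^{1/p}\le N\varepsilon^{1/p}.$$
Kantorovich duality finishes the proof. ∎

Let $\phi_\Gamma$ be the characteristic function of $P_\Gamma$. For a subspace $V\subseteq\mathbb R^d$, put
$$\|\psi\|_V=\sup_{u\in V,\,|u|\le1}|\psi(u)|,\qquad \Delta_V(\Gamma,\Gamma')=\|\phi_\Gamma-\phi_{\Gamma'}\|_V,\qquad \Delta=\Delta_{\mathbb R^d}.$$
Given $\Gamma,\Gamma'\in\mathcal G_{k,d}$ and $z\in\mathbb C^d$, define
$$F^z(t)=\int\exp\big(t\,\mu^Tz+\tfrac12t^2z^T\Sigma z\big)\,d(\Gamma-\Gamma').$$
For real $u$ with $|u|\le1$, this is a $2k$-term sum with bounded exponents. Proposition 6(a) gives
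$$\|F^u\|_{\mathbb D}\le C\Delta(\Gamma,\Gamma').\tag{2}$$
The coefficient $[F^z]_r$ is a form of degree $r$ in $z$. Restrict it to the span of $\operatorname{Re}z$ and $\operatorname{Im}z$, and use the equivalence of norms on binary forms. Then (2) gives
$$|[F^z]_r|\le C_r|z|^r\Delta(\Gamma,\Gamma')\qquad(z\in\mathbb C^d).\tag{3}$$

Let $W^{\rm cov}$ be the Wasserstein distance with cost $\|\Sigma-\Sigma'\|$.

**Proposition 9.** For all $\Gamma,\Gamma'\in\mathcal G_{k,d}$,
$$W(\Gamma,\Gamma')\le C\Delta(\Gamma,\Gamma')^{1/(4k-2)},\qquad W^{\rm cov}(\Gamma,\Gamma')\le C\Delta(\Gamma,\Gamma')^{1/(2k-1)}.$$

*Proof.* Put $\nu=\Gamma-\Gamma'$, and define the metric $\mathsf p(\theta,\theta')=|\mu-\mu'|+\|\Sigma-\Sigma'\|^{1/2}$. Apply Lemma 7 to all differences of means and of covariances in the union of the two supports. We get a unit vector $u$ such that the exponents of $F^u$ attached to $\theta$ and $\theta'$ are at distance at least $c\,\mathsf p(\theta,\theta')$. By Proposition 6(c) and (2),
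$$|\nu(J)|\,\mathsf p(J,J^c)^{4k-2}\le C\Delta(\Gamma,\Gamma').\tag{4}$$
Now apply Lemma 8, using $\mathsf d\le C\mathsf p$ for the first bound and $\|\Sigma-\Sigma'\|\le\mathsf p^2$ for the second. ∎

## 4. Reduction to bounded dimension

Proposition 9 alone gives the rate $(d/n)^{1/(8k-4)}$, which is not sharp. We show that the exponent $4k-2$ is needed only inside a subspace of bounded dimension. Outside it, the exponent improves to $2k$.

Let $s_j(A)$ be the $j$-th largest singular value of $A$, with $s_j(A)=0$ for $j>d$.

**Lemma 10.** Let $U$ be a $p$-dimensional space of symmetric $d\times d$ matrices, and let $h\ge1$ be an integer. There is a subspace $V$ with $\dim V\le ph$ such that
$$|Ay|\le p\,s_{h+1}(A)\,|y|\qquad\text{for all }A\in U,\ y\perp V.$$

*Proof.* We use Auerbach's choice of basis. For $\epsilon>0$, the set $S_\epsilon=\{A\in U:s_{h+1}(A)+\epsilon\|A\|\le1\}$ is compact and spans $U$. Choose $A_1,\dots,A_p\in S_\epsilon$ spanning a parallelepiped of maximal volume. By Cramer's rule, every element of $S_\epsilon$ has coordinates in $[-1,1]$ in this basis.

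For each $A_i$, take $\min(h,d)$ orthonormal eigenvectors belonging to the eigenvalues of largest absolute value. Let $V_\epsilon$ be the span of all these vectors. If $y\perp V_\epsilon$, then $|A_iy|\le|y|$ for all $i$. By homogeneity,
$$|Ay|\le p\big(s_{h+1}(A)+\epsilon\|A\|\big)|y|\qquad(A\in U).$$
Let $\epsilon\to0$ along a sequence for which the orthogonal projections onto $V_\epsilon$ converge. ∎

**Proposition 11.** For every $\Gamma_0\in\mathcal G_{k,d}$ there is a subspace $V=V(\Gamma_0)$, of dimension at most $C_k$, such that for all $\Gamma,\Gamma'\in\mathcal G_{k,d}$,
$$W(\Gamma,\Gamma')\le C\Big(\Delta_V(\Gamma,\Gamma')^{\frac1{4k-2}}+\Delta(\Gamma,\Gamma_0)^{\frac1{2k}}+\Delta(\Gamma',\Gamma_0)^{\frac1{2k}}\Big).$$

*Proof.* Let $\mathcal S_0$ be the set of covariances of $\Gamma_0$. Let $U$ be its span, put $p=\dim U\le k$, and put $h=4k(k+1)$. Let $V$ be spanned by:

- the subspace given by Lemma 10;
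- the means of $\Gamma_0$;
- for each pair $S,S'\in\mathcal S_0$, an eigenvector of $S-S'$ with eigenvalue $\pm\|S-S'\|$.

The main claim is that for every $\Gamma\in\mathcal G_{k,d}$ and every unit vector $y\perp V$,
$$\int|\mu^Ty|\,d\Gamma\le C\Delta(\Gamma,\Gamma_0)^{1/(2k)}.\tag{5}$$
To prove it, we construct a complex direction along which all exponents of $\Gamma_0$ vanish and all exponents of $\Gamma$ stay real. The construction adapts Brauer's diagonalization method [Br].

*Step 1: auxiliary vectors.* Let $\mathcal M$ and $\mathcal S$ be the sets of all means and all covariances of $\Gamma_0$ and $\Gamma$. Put
$$U_1=U,\qquad H_1=\big(\mathcal M\cup\{\Sigma y:\Sigma\in\mathcal S\}\big)^\perp.$$
For $i=1,\dots,p$, choose $0\ne A_i\in U_i$ and put $\lambda_i=\max\{|x^TA_ix|:x\in H_i,\ |x|\le1\}$.

- If $\lambda_i>0$, let $y_i$ be a maximizer and put $U_{i+1}=\{A\in U_i:y_i^TAy_i=0\}$.
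- If $\lambda_i=0$, put $y_i=0$ and let $U_{i+1}$ be any complement of $\mathbb RA_i$ in $U_i$.

In both cases put $H_{i+1}=H_i\cap\{\Sigma y_i:\Sigma\in\mathcal S\}^\perp$.

The matrices $A_1,\dots,A_p$ form a basis of $U$. For $i\le p$, the codimension of $H_i$ is at most $4k+2k(k-1)=h/2$. So $A_i$ differs from its compression to $H_i$ by a matrix of rank at most $h$. Hence $s_{h+1}(A_i)\le\lambda_i$, and Lemma 10 gives $|y^TA_iy|\le k\lambda_i$.

*Step 2: a triangular system.* Consider the equations
$$y^TA_iy+\sum_{l=1}^p\tau_l\,y_l^TA_iy_l=0\qquad(1\le i\le p).$$
The coefficient $y_l^TA_iy_l$ vanishes for $l<i$. Its absolute value is $\lambda_i$ for $l=i$ and at most $\lambda_i$ for $l>i$. If $\lambda_i=0$, equation $i$ is trivial and we take $\tau_i=0$. Back substitution gives a real solution with $|\tau_i|\le k2^{p-i}$.

Put $z=y+\sum_l\sqrt{\tau_l}\,y_l\in\mathbb C^d$, so that $|z|\le C_k$. By the choice of the spaces $H_i$, for all $\mu\in\mathcal M$ and $\Sigma\in\mathcal S$,
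$$\mu^Tz=\mu^Ty,\qquad z^T\Sigma z=y^T\Sigma y+\sum_l\tau_l\,y_l^T\Sigma y_l.$$
Both numbers are real. Both vanish when $(\mu,\Sigma)$ is an atom of $\Gamma_0$.

*Step 3: proof of (5).* For the pair $\Gamma,\Gamma_0$ we now have
$$F^z(t)=\int\exp\big(t\,\mu^Ty+\tfrac12t^2z^T\Sigma z\big)\,d\Gamma-1.$$
This is a real sum with bounded exponents and only $k+1$ terms. By Proposition 6(a) and (3),
$$\|F^z\|_{\mathbb D}\le C|F^z|_{2k}\le C\Delta(\Gamma,\Gamma_0).$$
Apply Proposition 6(c) with $m=2k$. Then apply Lemma 8 to these terms, measuring distance by the difference of the linear coefficients of their exponents. This gives (5).

*Step 4: conclusion.* Let $\Pi$ be the orthogonal projection onto $V$, and define
$$\kappa(\mu,\Sigma)=|\mu-\Pi\mu|+2\min_{S\in\mathcal S_0}\|\Sigma-S\|.$$
Apply (5) once for each atom of $\Gamma$ with $\mu\notin V$, taking $y$ parallel to $\mu-\Pi\mu$. Together with the covariance bound of Proposition 9 and $\Delta\le2$, this gives
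$$\int\kappa\,d\Gamma\le C\Delta(\Gamma,\Gamma_0)^{1/(2k)}.$$
The same holds for $\Gamma'$.

Let $\pi\theta=(\Pi\mu,\Pi\Sigma\Pi)$, regarded as a Gaussian parameter on $V$. For $S,S'\in\mathcal S_0$ we have $\|\Pi(S-S')\Pi\|=\|S-S'\|$. Therefore
$$\mathsf d(\theta,\theta')\le\mathsf d(\pi\theta,\pi\theta')+\kappa(\theta)+\kappa(\theta').$$
Lift an optimal coupling of $\pi_\#\Gamma$ and $\pi_\#\Gamma'$ to a coupling of $\Gamma$ and $\Gamma'$, and integrate this inequality. Proposition 9, applied on $V$, bounds the first term by $C\Delta_V(\Gamma,\Gamma')^{1/(4k-2)}$. ∎

## 5. Upper bounds

### Upper bound in Theorem 1

The loss is bounded, so we may assume $n\ge2$. Split the sample into two halves, with empirical characteristic functions $\hat\phi_1$ and $\hat\phi_2$. For each fixed subspace $V\ne0$,
$$\mathbb E\|\hat\phi_i-\phi_\Gamma\|_V\le C\big(\sqrt{\dim V/n}+\eta\big).\tag{6}$$

To see this, couple each observation with a sample $X\sim P_\Gamma$ so that they differ with probability at most $\eta$. This costs at most $2\eta$. For the clean samples, apply symmetrization and the contraction principle [LT] to the $1$-Lipschitz functions $\sin x$ and $\cos x-1$. The resulting bound is $C(\mathbb E|\Pi X|^2/n)^{1/2}$, where $\Pi$ projects onto $V$. Finally, $\mathbb E|\Pi X|^2\le R^2+v_+\dim V$.

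Put $\varepsilon_0=n^{-1/2}+\eta$ and $\varepsilon_1=(d/n)^{1/2}+\eta$. By compactness there is a finite set $\mathcal N\subset\mathcal G_{k,d}$ that is $n^{-1/2}$-dense for $\Delta$. The estimator has two stages.

1. Let $\hat\Gamma_0$ minimize $\|\hat\phi_1-\phi_{\Gamma'}\|_{\mathbb R^d}$ over $\Gamma'\in\mathcal N$. Put $V=V(\hat\Gamma_0)$.
2. Let $\hat\Gamma$ minimize $\varepsilon_0^{-1}\|\hat\phi_2-\phi_{\Gamma'}\|_V+\varepsilon_1^{-1}\|\hat\phi_2-\phi_{\Gamma'}\|_{\mathbb R^d}$ over $\Gamma'\in\mathcal N$.

The subspace $V$ has dimension at most $C_k$ and is independent of $\hat\phi_2$. Compare each minimizer with a point of $\mathcal N$ nearest to $\Gamma$. By (6) and the triangle inequality,
$$\mathbb E\Delta(\hat\Gamma_0,\Gamma)+\mathbb E\Delta(\hat\Gamma,\Gamma)\le C\varepsilon_1,\qquad \mathbb E\Delta_V(\hat\Gamma,\Gamma)\le C\varepsilon_0.$$
Proposition 11 and Jensen's inequality give
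$$\mathbb EW(\hat\Gamma,\Gamma)\le C\big(\varepsilon_0^{1/(4k-2)}+\varepsilon_1^{1/(2k)}\big).$$
Since $\eta^{1/(2k)}\le\eta^{1/(4k-2)}$, this is the stated bound. ∎

### Upper bound in Theorem 2

Here constants may also depend on $d$ and $\Gamma_0$. If $k_0=1$, use Theorem 1. Otherwise put $\ell=k-k_0+1$, and let $\gamma$ be the least $\mathsf p$-distance between atoms of $\Gamma_0$. For small $r$, every measure in the neighbourhood has an atom in each of the $k_0$ balls of $\mathsf p$-radius $\gamma/4$ about those atoms.

Take $\Gamma,\Gamma'$ in the neighbourhood. In the union of their supports, join two points if their $\mathsf p$-distance is less than $\gamma/(8k)$. Each connected component $I$ has diameter less than $\gamma/4$, so it meets at most one of the balls. It therefore misses at least $k_0-1$ atoms of each measure, and $|I|\le2\ell$.

Choose $u$ as in Proposition 9. Proposition 6(b) and (2) give $\|(F^u)_I\|_{\mathbb D}\le C\Delta(\Gamma,\Gamma')$. Apply Proposition 6(c) to each $(F^u)_I$ with the subset $J\cap I$, and sum over $I$. This gives (4) with exponent $4\ell-2$.

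Lemma 8 now yields $W\le C\Delta^{1/(4\ell-2)}$ on the neighbourhood. By (6), the first-stage estimator, computed over a net of the neighbourhood, has risk at most $Cn^{-1/(8\ell-4)}$. ∎

## 6. Lower bounds

Two centred scale mixtures can match $4k-3$ moments. But a dilation by $\delta$ leaves their parameters only $\delta^2$ apart. The sharp lower bound needs a matching pair whose means differ.

**Proposition 12.** For every $k\ge2$ there is a sum
$$F(t)=\sum_{j=1}^{2k}c_je^{\alpha_jt+\beta_jt^2/2}=O(t^{4k-2})$$
with $k$ positive and $k$ negative coefficients, such that $\alpha_{2k}\ne\alpha_j$ for all $j<2k$.

*Proof.* Write $F_x$ for the sum defined by $x=(c_j,q_j)_{j\le N}\in\mathbb R^{3N}$, and put $m=2N-2$. Call $x$ *extremal* if:

- the $c_j$ are nonzero and the $q_j$ are distinct;
- $F_x=t^m+O(t^{m+1})$;
- the map $x\mapsto([F_x]_r)_{0\le r\le m}$ is a submersion at $x$.

For $N=1$, the sum $F_x=1$ is extremal. We show how to add one term.

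Let $x$ be extremal. Let $\sigma$ be a smooth local right inverse of the coefficient map, with $\sigma(0,\dots,0,1)=x$. Write
$$e^{\xi t-t^2/2}=\sum_rh_r(\xi)t^r.$$
Then $r!\,h_r$ is the $r$-th Hermite polynomial. Its roots are real, simple and symmetric about $0$, and $h_{r+1}'=h_r$. Choose a root $\xi_0$ of $h_{m+1}$ and put $p^0=(h_r(\xi_0))_{0\le r\le m}$. Note that $p_m^0\ne0$.

For $(\epsilon,p,\xi)$ near $(0,p^0,\xi_0)$, put $w_r=\epsilon^{m-r}p_r/p_m$ for $0\le r\le m$. For $\epsilon>0$, consider the $(N+1)$-term sum
$$G(t)=p_m\epsilon^{-m}F_{\sigma(w)}(\epsilon t)-e^{\xi t-t^2/2}.$$
Its first coefficients are
$$[G]_r=p_r-h_r(\xi)\quad(r\le m),\qquad [G]_{m+1}=\epsilon p_m[F_{\sigma(w)}]_{m+1}-h_{m+1}(\xi).$$
These expressions extend smoothly to $\epsilon=0$ and vanish at $(0,p^0,\xi_0)$. Their Jacobian determinant in $(p,\xi)$ at that point is $-h_m(\xi_0)\ne0$. By the implicit function theorem, for each small $\epsilon>0$ there is a nearby $(p,\xi)$ where they all vanish and the Jacobian is still invertible.

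For small $\epsilon$, the coefficients of the sum $G$ are nonzero and its exponents are distinct. Lemma 4 gives $[G]_{m+2}\ne0$. Scaling all coefficients changes $[G]_{m+2}$ and leaves the lower Taylor coefficients zero. So the coefficient map of order $m+2$ is a submersion, and $G/[G]_{m+2}$ is extremal.

Up to a common sign, the old terms keep their signs and the new term has the sign of $-h_m(\xi_0)$. If $N\ge3$, then $h_{m+1}$ has at least two positive roots, and $h_m=h'_{m+1}$ alternates in sign along them. We can then give the new term either sign while keeping $\xi_0>0$.

Start from any extremal three-term sum. Its coefficients add up to zero, so two have one sign and one has the other. Add terms until there are $k$ of each sign. In the last step, the new linear coefficient is close to $\xi_0>0$ and all the others are $O(\epsilon)$. ∎

### From vanishing coefficients to close distributions

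By rescaling the data, assume $v_-<1<v_+$. Let $F=\sum_jc_je^{\alpha_jt+\beta_jt^2/2}=O(t^m)$ be a nonzero sum with $m\ge1$. Normalize it so that its positive coefficients add up to $1$. The negative ones then add up to $-1$.

For a unit vector $u$ and small $\delta>0$, let $\Gamma^\pm_{\delta,u}$ put mass $|c_j|$ at $(\delta\alpha_ju,\ I+\delta^2\beta_juu^T)$ for each $j$ with $\pm c_j>0$. We claim that
$$\chi^2\big(P_{\Gamma^+_{\delta,u}}\,\big\|\,P_{\Gamma^-_{\delta,u}}\big)\le C_F\,\delta^{2m}.\tag{7}$$

Only the coordinate along $u$ matters. The difference of its two densities is
$$f_\delta(x)=\sum_jc_j\varphi_{1+\delta^2\beta_j}(x-\delta\alpha_j),$$
with Fourier transform $e^{-t^2/2}F(i\delta t)$. Hence $\partial_\delta^rf_\delta$ vanishes at $\delta=0$ for $r<m$. For small $|\delta|$ we have $|\partial_\delta^mf_\delta(x)|\le Ce^{-2x^2/5}$, and both densities are at least $ce^{-3x^2/5}$. Taylor's theorem gives $|f_\delta(x)|\le C\delta^me^{-2x^2/5}$, and (7) follows.

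### Lower bound in Theorem 1

Take $F$ from Proposition 12 and fix $u$. The distributions of the $\alpha_j$ under the positive and negative weights differ. Therefore
$$W(\Gamma^+_{\delta,u},\Gamma^-_{\delta,u})\ge c\delta,\qquad \chi^2\le C\delta^{8k-4},\qquad \mathrm{TV}\le C\delta^{4k-2},\tag{8}$$
where the last two quantities refer to the two mixtures.

For $\delta=c'n^{-1/(8k-4)}$ with $c'$ small, Le Cam's two-point method gives $\mathcal R\ge cn^{-1/(8k-4)}$. For $\delta=c'\eta^{1/(4k-2)}$, the law $Q=P_{\Gamma^-_{\delta,u}}$ is admissible for both mixing measures. Hence $\mathcal R\ge c\eta^{1/(4k-2)}$.

For completeness we recall the remaining bound from [Bu], which uses the quadrature construction of [DKS, WY]. Let $(x_j,w_j)$ be the $k$-point Gauss–Hermite rule. Then
$$F=\sum_jw_je^{x_jt-t^2/2}-1=O(t^{2k}),$$
so (7) gives $\mathrm{KL}(P_{\Gamma^+_{\delta,u}}\|N(0,I))\le C\delta^{4k}$.

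If $d$ exceeds an absolute constant $d_0$, there are $e^{cd}$ unit vectors with pairwise $|u^Tu'|\le1/2$. The means of $\Gamma^+_{\delta,u}$ lie on the line $\mathbb Ru$, so these measures are $c\delta$-separated in $W$. Fano's inequality with $\delta=c'\min\{1,(d/n)^{1/(4k)}\}$ gives $\mathcal R\ge c\delta$. If $d\le d_0$, this term is at most $Cn^{-1/(8k-4)}$ and is already covered. ∎

### Lower bound in Theorem 2

Build the pair (8) with $\ell=k-k_0+1\ge2$ in place of $k$. Choose an atom $(\mu_0,\Sigma_0)$ of $\Gamma_0$. Replace that component, keeping its total weight, by the image of either mixture under $x\mapsto\mu_0+\Sigma_0^{1/2}x$.

For small $\delta$, both resulting measures have at most $k$ atoms and lie in the neighbourhood. Their $W$-distance is at least $c\delta$. By convexity, the KL divergence between their mixtures is at most $C\delta^{8\ell-4}$. Le Cam's method finishes the proof. ∎

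## 7. Proof of Theorem 3

In this section constants depend only on $k$, and $m=4k-2$. Let $p_1,\dots,p_N$, with $N\le2k$, be the distinct Gaussian densities in the two supports, with the metric $\mathrm{TV}$. Write
$$\nu=\Gamma-\Gamma'=\sum_jc_j\delta_{p_j},\qquad f=\sum_jc_jp_j,\qquad f_J=\sum_{j\in J}c_jp_j,\qquad \varepsilon=\|f\|_1\le2.$$
For a set $J$ of components with a base point $p\in J$, define its internal cost
$$E(J,p)=\sup\Big\{\sum_{j\in J}c_j\big(g(p_j)-g(p)\big):g\text{ is }1\text{-Lipschitz}\Big\}.$$
If $|\psi|\le1$, then $p_j\mapsto\int\psi p_j$ is $2$-Lipschitz. Hence
$$\|f_J-\nu(J)p\|_1\le2E(J,p).\tag{9}$$

**Lemma 13.** There is an absolute constant $\delta_1\in(0,1)$ with the following property. If $J$ has diameter at most $\delta_1$ and distance at least $\rho\in(0,1]$ from its complement, then
$$|\nu(J)|\le C\big(\varepsilon\rho^{-m}+E(J,p)\big).$$

*Proof.* We apply Proposition 6(d) to the function $f/p$ along random lines. By affine invariance, assume that $p=\varphi$ is the standard Gaussian density. Write
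$$\log(p_j/\varphi)(x)=\text{const}+b_j^Tx+\tfrac12x^TB_jx,\qquad \omega_j=(b_j,B_j)=(\Sigma_j^{-1}\mu_j,\ I-\Sigma_j^{-1}).$$
Give pairs $(b,B)$, with $B$ symmetric, the inner product $b^Tb'+\operatorname{tr}(BB')$ and its norm $|\cdot|$.

*Step 1: parameter distances.* If $\Sigma_j$ has eigenvalues $\lambda_i$, then
$$-\log\int\sqrt{p_j\varphi}=\tfrac12\sum_i\log\cosh\big(\tfrac12\log\lambda_i\big)+\tfrac14\mu_j^T(I+\Sigma_j)^{-1}\mu_j.$$
For $j\in J$ the left side is at most $-\log(1-\delta_1)$. So a small absolute $\delta_1$ ensures $|\omega_j|\le1/4$ for all $j\in J$.

Next, $|\omega_i-\omega_j|\ge c\rho$ for $i\in J$ and $j\notin J$. This is clear if the distance exceeds $1/4$. Otherwise the segment between the two parameters lies in the ball $|\omega|\le1/2$. Gaussians in that ball have $|\mu|\le1$ and $\Sigma\preceq2I$. Under any of them, the Gaussian Poincaré inequality gives
$$\operatorname{Var}\big(b^TX+\tfrac12X^TBX\big)\le2\,\mathbb E|b+BX|^2\le C|(b,B)|^2.$$
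This bounds the Hessian of the log-partition function. Hence $\mathrm{KL}(p_i\|p_j)\le C|\omega_i-\omega_j|^2$, and Pinsker's inequality gives the claim.

*Step 2: random lines.* By Lemma 7, there is $\omega=(b,B)$ with $|\omega|=1/2$ and $|\langle\omega,\omega_i-\omega_j\rangle|\ge c\rho$ for all $i\in J$, $j\notin J$. Put
$$u(x)=b+Bx,\qquad T_tx=x+tu(x),\qquad a_j(x)=(b_j+B_jx)^Tu(x).$$
For each fixed $x$, the function
$$t\mapsto\frac f\varphi(T_tx)=\sum_jc_j\frac{p_j(x)}{\varphi(x)}\exp\Big(a_j(x)t+\tfrac12u(x)^TB_ju(x)\,t^2\Big)\tag{10}$$
is an $N$-term sum.

Let $X\sim\varphi$. Then $\mathbb Ea_j(X)=\langle\omega,\omega_j\rangle$, so $\|a_i-a_j\|_{L^2(\varphi)}\ge c\rho$ for $i\in J$, $j\notin J$. The Carbery–Wright inequality [CW] states that every nonzero polynomial $a$ of degree at most two satisfies
$$\mathbb P\big(|a(X)|\le\tau\|a\|_{L^2(\varphi)}\big)\le C\sqrt\tau,$$
with $C$ independent of the dimension.

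The variables $|u(X)|$, $X^Tu(X)-\operatorname{tr}B$ and, for $j\in J$, $|b_j+B_jX|$ all have second moment at most $1$. By Markov's inequality and a union bound, there is a set $\Omega$ with $\int_\Omega\varphi\ge1/2$ on which these variables are at most $C$ in absolute value and
$$|a_i(x)-a_j(x)|\ge c\rho\qquad(i\in J,\ j\notin J).$$
For $x\in\Omega$, the exponents in (10) indexed by $J$ are bounded, and $J$ is $c\rho$-separated. Proposition 6(d) gives
$$\frac{|f_J(x)|}{\varphi(x)}\le C\rho^{-m}\int_0^1\frac{|f|}{\varphi}(T_tx)\,dt.\tag{11}$$

*Step 3: integration.* Since $\|B\|\le1/2$, the map $T_t$ is an affine bijection for $0\le t\le1$, and $|\log\det(I+tB)-t\operatorname{tr}B|\le\operatorname{tr}(B^2)\le1/4$. For $x\in\Omega$ we therefore have
$$\log\frac{\varphi(x)}{\varphi(T_tx)\det(I+tB)}\le t\big(x^Tu(x)-\operatorname{tr}B\big)+\tfrac12t^2|u(x)|^2+\tfrac14\le C.$$
Multiply (11) by $\varphi(x)$, integrate over $\Omega$, and change variables by $T_t$. This gives $\int_\Omega|f_J|\le C\rho^{-m}\varepsilon$. By (9),
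$$\tfrac12|\nu(J)|\le\int_\Omega|\nu(J)|\varphi\le\int_\Omega|f_J|+2E(J,p).\qquad∎$$

### The inequality

Put $\delta_0=\delta_1/(2k)$. Start with singleton clusters, which have internal cost $0$. As long as two clusters are within distance $\delta_0$, merge a closest pair $(J,p)$, $(J',p')$ and keep $p$ as the base point.

Let $\rho$ be the distance between the pair being merged. Successive merging distances do not decrease, so $J\cup J'$ has diameter at most $2k\rho\le\delta_1$. Thus
$$E(J\cup J',p)\le E(J,p)+E(J',p')+2k\rho\,|\nu(J')|.$$
We also have
$$\rho\,|\nu(J')|\le C\big(\varepsilon^{1/m}+E(J',p')\big).$$
If $\rho\le\varepsilon^{1/m}$, this follows from $|\nu(J')|\le1$. Otherwise it follows from Lemma 13, because $J'$ has distance $\rho$ from its complement and $\varepsilon\rho^{1-m}\le\varepsilon^{1/m}$.

There are fewer than $2k$ merges. By induction, every cluster has internal cost at most $C\varepsilon^{1/m}$.

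The final clusters are more than $\delta_0$ apart. Lemma 13 with $\rho=\delta_0$ gives $|\nu(J)|\le C\varepsilon^{1/m}$ for each of them. A $1$-Lipschitz function $g$ can be shifted so that $|g|\le1$. Summing over the final clusters, with base points $p_J$, gives
$$\int g\,d\nu\le\sum_J\big(E(J,p_J)+|\nu(J)|\big)\le C\varepsilon^{1/m}.$$
Since $\varepsilon=2\,\mathrm{TV}(P_\Gamma,P_{\Gamma'})$, Kantorovich duality proves the inequality.

### Sharpness and the minimax rate

Two univariate Gaussians with bounded means and variances in $[1/2,2]$ have total variation distance at least $c|\mu-\mu'|$. To see this, threshold at the midpoint of the means. So the pair in (8) has $W_{\rm TV}\ge c\delta$, while its mixtures are within $C\delta^{4k-2}$ in total variation. This shows that the exponent is optimal. The two-point arguments of §6 then give the minimax lower bound.

For the upper bound, fix $d$, on which constants may now depend. The sets on which one $k$-mixture density exceeds another form a family definable in the real exponential field. That field is o-minimal [Wi], so the family has finite VC dimension [La]. The minimum distance estimator of Yatracos [DL] therefore returns a $k$-mixture with
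$$\mathbb E\,\mathrm{TV}(P_{\hat\Gamma},P_\Gamma)\le C\eta+C_{k,d}\,n^{-1/2}.$$
The inequality just proved and Jensen's inequality complete the proof. ∎
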